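# Integral R = T theorems and level raising for reducible mod p Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge5$. We prove that the universal ordinary pseudodeformation ring of an odd, reducible, $p$-distinguished mod $p$ representation of $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$ is isomorphic to a Hecke algebra. The isomorphism is integral, and there is no hypothesis on Selmer groups or on the set of ramified primes. We also prove $R=\mathbb T$ for the weight two Eisenstein Hecke algebra at every squarefree level, and we prove the level raising conjecture of Billerey and Menares.

## 1. Introduction

Let $p\ge5$ be prime. Let $\mathcal O\subset\overline{\mathbf Q}_p$ be the ring of integers of a finite extension of $\mathbf Q_p$, with uniformizer $\varpi$ and residue field $\mathbf F$. Let $S\ni p$ be a finite set of primes, and $G$ the Galois group of the maximal extension of $\mathbf Q$ unramified outside $S\cup\{\infty\}$. Write $G_\ell$ for the local Galois group at $\ell$, $\phi_\ell$ for an arithmetic Frobenius, $\kappa$ for the cyclotomic character and $\omega$ for its reduction.

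Fix an odd character $\psi=\psi_0\kappa^{k-1}:G\to\mathcal O^\times$, with $k\ge2$ and $\psi_0$ of finite order. Assume $\bar\psi|_{G_p}\neq1$, and put $\bar\rho=\bar\psi\oplus1$. For a cuspidal or Eisenstein eigenform $f$, let $\rho_f$ be its semisimple $p$-adic Galois representation.

### 1.1. Known results

Skinner and Wiles [SW2] proved that irreducible ordinary lifts of $\bar\rho$ are modular; see [P, DT] for later work. This identifies the characteristic zero points of a pseudodeformation ring $R$ with those of a Hecke algebra $\mathbb T$. It does not exclude torsion or nilpotents in $R$. To my knowledge, the known integral theorems $R=\mathbb T$ all restrict the level or the arithmetic of $\bar\rho$. The main cases are these.

* Certain class groups or Selmer groups are assumed to be small [SW1, BK, WW1].
* The weight is two and the level is a prime [CE, WW2] or, under congruence conditions, the square of a prime [LW, LMP].
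* The weight is two and the level is squarefree. Wake and Wang-Erickson [WW3] treat the case where exactly one Atkin–Lehner sign is $-1$, and certain products of two primes. Their method forces $\mathbb T$ to be a complete intersection, which fails in general, and they note that "a new idea is needed". With Hsu [HWW] they treat some two-prime levels where $\mathbb T$ has rank three.

Level raising for reducible $\bar\rho$ is also incomplete. Billerey and Menares [BM, Conj. 3.2] predicted the squarefree levels of the newforms of weight $k\ge4$ that lift $\omega^{k-1}\oplus1$, and proved their prediction at prime level. Gaba and Popa [GP] proposed a refinement with signs. Kumar and Mishra [KM] studied levels with two prime factors. Deo [D] proved many cases with $p\nmid\varphi(N)$, assuming that a Selmer group has dimension at most one.

### 1.2. New results

**Theorem A.** *Let $R$ be the universal ring for ordinary pseudodeformations of $\bar\rho$ on $G$ with determinant $\psi$. Consider the weight $k$ eigenforms $f$ such that $\rho_f$ factors through $G$, lifts $\bar\rho$, has determinant $\psi$, and has on $G_p$ an unramified quotient lifting $1$. Let $\mathbb T$ be the $\mathcal O$-algebra generated by the $T_\ell$, $\ell\notin S$, acting on these forms. Then $R\cong\mathbb T$.*

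Now let $N$ be squarefree, possibly divisible by $p$. Let $\epsilon=(\epsilon_\ell)_{\ell\mid N}$ be signs, not all $+1$. Consider the algebra generated on $M_2(\Gamma_0(N))$ by the $T_\ell$ for $\ell\nmid N$ and the involutions $w_\ell$ for $\ell\mid N$. Let $\mathbb T_N^\epsilon$ be its completion at $(p,\ T_\ell-\ell-1,\ w_\ell-\epsilon_\ell)$. Let $R_N^\epsilon$ be the pseudodeformation ring of [WW3], recalled in §6.

**Theorem B.** *The map $R^\epsilon_N\to\mathbb T^\epsilon_N$ is an isomorphism for all such $N$ and $\epsilon$.*

**Theorem C.** *Let $k\ge4$ be even, $p>k+1$, and $N$ squarefree and prime to $p$. Fix any signs $(\epsilon_\ell)_{\ell\mid N}$. There is a newform $f\in S_k(\Gamma_0(N))$ with these Atkin–Lehner signs and with $\bar\rho_f^{\,\mathrm{ss}}=\omega^{k-1}\oplus1$ if and only if both of the following hold:*

1. *$p\mid(1+\epsilon_\ell\ell^{k/2-1})(1+\epsilon_\ell\ell^{k/2})$ for every $\ell\mid N$;*
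2. *$p\mid B_k\prod_{\ell\mid N}(1+\epsilon_\ell\ell^{k/2})$.*

Let the signs vary. Then a newform of level $N$ exists exactly when $p\mid(\ell^k-1)(\ell^{k-2}-1)$ for all $\ell\mid N$, and either $p\mid B_k$ or $p\mid\ell^k-1$ for some $\ell\mid N$. This is the full Billerey–Menares conjecture.

### 1.3. Method

The starting point is the argument of Klosin and Papikian [KP, §2]. They study the non-split extension of $\mu_p$ by $\mathbf Z/p$ inside $J_0(N)$. They view its reducible deformations as classes in a Selmer group of a character, and they bound that group. This shows that the reducible locus is a point, in a situation where the Selmer group is cyclic.

We also control the reducible locus by the Galois cohomology of characters, but we let it have any dimension. We deform the split representation $\bar\rho$, so that the diagonal torus grades the deformation ring $A$, and $R=A_0$. By a finiteness theorem of Pan, the special fibre of $\operatorname{Spec}A$ consists only of the upper and lower triangular loci. Euler characteristic formulas bound the degrees of the equations of $A$. These bounds show that the local cohomology along the two loci cannot produce torsion in degree zero. Two other steps of [KP] reappear: the Selmer bound, in Lemma 5.1(c), and the use of Vatsal's theorem, in §6.

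Several other ideas are borrowed. The graded ring comes from Bellaïche–Chenevier [BC]. Presentations over local deformation rings are due to Böckle [Bö] and Kisin. Deducing flatness from finiteness and a count of relations is an idea of de Jong, Böckle and Khare–Wintenberger. Deo [D] used Pan's theorem for level raising. Degree bounds on local cohomology are familiar from the invariant theory of tori [St].

### 1.4. Cited theorems

Besides standard Galois cohomology and local–global compatibility, we use the following four results. The facts on $J_0(N)$ that we need are stated in §6.

* **(SW)** [SW2, Introduction]. Let $\rho:G\to\mathrm{GL}_2(\overline{\mathbf Q}_p)$ be irreducible, with determinant $\psi$ and semisimplified reduction $\bar\rho$. If $\rho|_{G_p}$ has an unramified quotient, then $\rho$ comes from a newform of weight $k$.
* **(P)** [P, Thm. 5.1.2]. The universal ring for pseudodeformations of $\bar\rho$ with determinant $\psi$ that are a sum of two characters on $G_p$ is finite over $\mathcal O[[1+p\mathbf Z_p]]$. This algebra acts through the inertial restriction of the character lifting $1$.
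* **(NT)** [NT, Thm. 5.4]. If a newform $f$ of weight at least $2$ does not have CM by a subfield of $\mathbf Q(\mu_{p^\infty})$, then the Bloch–Kato group $H^1_f(\mathbf Q,\mathrm{ad}^0\rho_f)$ is zero.
* **(So)** [So]. We have $H^2(G,\overline{\mathbf Q}_p(\chi\kappa^k))=0$ for $\chi$ of finite order and $k\ge2$.

## 2. Graded deformation rings

### 2.1. Lifts

A *graded ring* will mean a commutative $\mathcal O$-algebra $D=\bigoplus_{j\in\mathbf Z}D_j$ such that:

* $D_0$ is complete Noetherian local with residue field $\mathbf F$;
* $D$ is finitely generated over $D_0$;
* $\mathfrak m_D=\mathfrak m_{D_0}\oplus\bigoplus_{j\ne0}D_j$ is an ideal.

Morphisms preserve the grading and the ideals $\mathfrak m_D$. Each $D_j$ is finite over $D_0$, and Nakayama's lemma holds for finitely generated graded modules. For variables $x_i$ with assigned degrees, the *free* graded ring $\mathcal O\{x\}$ consists of the finite sums of homogeneous power series in $\mathcal O[[x]]$.

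A *lift* over $D$ is a continuous homomorphism $\rho=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ from $G$ or $G_\ell$ to $\mathrm{GL}_2(D)$, with determinant $\psi$ and reduction $\bar\rho$, whose entries satisfy
$$a,d\in D_0,\qquad b\in D_1,\qquad c\in D_{-1}.$$
For lifts of $G$ we also require $\rho(\iota)=\mathrm{diag}(-1,1)$, where $\iota$ is a fixed complex conjugation.

All lifts factor through one topologically finitely generated quotient of the Galois group. Take variables for the matrix entries of its generators. The relations between them are homogeneous, so there is a universal lift over a graded ring.

Put $M_1=\mathbf F(\bar\psi)$, $M_0=\mathbf F$, $M_{-1}=\mathbf F(\bar\psi^{-1})$, and $M_j=0$ for other $j$. Let $D'\to D$ be a *small extension of degree $j$*, meaning a surjection whose kernel is a copy of $\mathbf F$ in degree $j$. The obstruction to extending a lift to $D'$ lies in $H^2(-,M_j)$. If it vanishes, the extensions form a torsor under $Z^1(G_\ell,M_j)$ in the local case. In the global case they form a torsor under the cocycles vanishing at $\iota$, which we identify with $H^1(G,M_j)$.

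### 2.2. Local conditions

A *datum* $\mathcal D$ specifies one condition at each prime of $S$. At $p$ there are two choices.

* **(ord)** For some $\xi\in D_{-1}$, the line spanned by $\binom1\xi$ is $G_p$-stable, and $G_p$ acts on the quotient by an unramified character $\lambda$.
* **(fl)** Allowed when $\psi=\kappa$. Condition (ord) holds, and $\rho|_{G_p}$ is finite flat modulo every power of $\mathfrak m_D$.

In the second case (ord) already follows from flatness, by the connected–étale sequence.

For $\ell\ne p$, let $\tau_\ell$ generate the pro-$p$ quotient of inertia. Put $\Phi=\rho(\phi_\ell)$ and $\nu=\rho(\tau_\ell)-1$. There are three choices. The last two require that $\psi$ be unramified at $\ell$, and they depend on an element $u_\ell\in\mathcal O^\times$ with $\psi(\phi_\ell)=\ell u_\ell^2$.

* **(free)** No condition.
* **(us)** Unramified or Steinberg: $\operatorname{tr}\nu=0$ and $(\Phi-\ell u_\ell)\nu=0$.
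* **(st)** Steinberg: (us) holds and $\det(\Phi-\ell u_\ell)=0$. Here we assume $u_\ell\equiv1$ or $\ell u_\ell\equiv1\pmod\varpi$, so that $\bar\rho$ satisfies the condition.

Each condition is cut out by a homogeneous ideal. For (ord), choose $g_0\in G_p$ with $\bar\psi(g_0)\neq1$. By Hensel's lemma there is a unique $\xi\in D_{-1}$ for which $\binom1\xi$ is an eigenvector of $\rho(g_0)$, and the remaining requirements are homogeneous equations. For (fl), use that finite flatness is preserved by sums and subquotients.

Let $A=A_{\mathcal D}$ carry the universal lift $\rho$ of type $\mathcal D$. Put
$$R=R_{\mathcal D}=A_0,\qquad\mathfrak r=A_1A_{-1}\subset R.$$
Thus $\mathfrak r$ is the ideal of reducibility. The $R$-modules $A_1$ and $A_{-1}$ are generated by the values of $b$ and $c$ respectively. We have
$$2a(g)=\operatorname{tr}\rho(g)-\operatorname{tr}\rho(\iota g),\quad 2d(g)=\operatorname{tr}\rho(g)+\operatorname{tr}\rho(\iota g),\quad b(g)c(h)=a(gh)-a(g)a(h).\tag{1}$$
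So $R$ is topologically generated by the $\operatorname{tr}\rho(\phi_\ell)$, $\ell\notin S$.

The ring $R$ is the universal pseudodeformation ring with these conditions in the sense of Wake and Wang-Erickson. Indeed, they impose conditions on Cayley–Hamilton algebras. The idempotents $(1\mp\iota)/2$ make such an algebra a generalized matrix algebra $\begin{pmatrix}R'&B\\C&R'\end{pmatrix}$. The graded ring $\mathrm{Sym}_{R'}(B\oplus C)/(b\otimes c-bc)$ has components $B,R',C$ in degrees $1,0,-1$ [BC, §1.3]. Conversely, these three components of a graded ring form a generalized matrix algebra. Under this dictionary our conditions are those of [WW3], with (us) written on the generators $\phi_\ell,\tau_\ell$.

### 2.3. The main statement

Let $\mathcal F_{\mathcal D}$ be the set of eigensystems $f$ as in Theorem A that also satisfy the following.

* In case (fl), $\rho_f$ is crystalline at $p$.
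* At an (st) prime, $f$ is a cusp form which is Steinberg at $\ell$, with $a_\ell(f)=u_\ell$.
* At a (us) prime, either the same holds or $\rho_f$ is unramified.

Each $f\in\mathcal F_{\mathcal D}$ defines a point of $R$. To see this, realize $\rho_f$ over a finite extension $K$ of $\mathcal O[1/p]$, with $\rho_f(\iota)=\mathrm{diag}(-1,1)$. Let $D\subset K[T^{\pm1}]$ be generated over $\mathcal O+\mathfrak m_K$ by the elements $b(g)T$ and $c(g)T^{-1}$. By (1), $D$ is a graded ring and $\begin{pmatrix}a&bT\\cT^{-1}&d\end{pmatrix}$ is a lift. The homogeneous equations of $\mathcal D$ can be checked at $T=1$. Finite flatness in case (fl) holds because $D^2=\bigoplus_j(D_j\oplus D_{j-1})$, and each summand embeds in $\rho_f$.

So $R$ surjects onto the algebra $\mathbb T_{\mathcal D}$ generated by the $T_\ell$, $\ell\notin S$, acting on $\mathcal F_{\mathcal D}$.

Let $\mathrm{Sel}_{\mathcal D}\subset H^1(G,M_{-1})$ consist of the classes that are trivial at $p$ and are unramified at each (us) or (st) prime with $\ell u_\ell\not\equiv1$. These are exactly the classes for which
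$$\begin{pmatrix}\bar\psi&0\\Tc&1\end{pmatrix},\qquad\deg T=-1,\tag{2}$$
has type $\mathcal D$. This is true both over $\mathbf F[T]$ and over $\mathbf F[T]/T^2$. In particular $\mathrm{Sel}_{\mathcal D}$ is dual to $A_{-1}/\mathfrak m_RA_{-1}$.

**Theorem 2.1.** *Assume that at least one of the following holds:*

* *(H1) $\bar\psi\neq\omega^{\pm1}$ as characters of $G$;*
* *(H2) some prime is free;*
* *(H3) $\bar\psi=\omega$ and the condition at $p$ is (ord).*

*Then:*

*(a) If there is no (st) prime, $R_{\mathcal D}\to\mathbb T_{\mathcal D}$ is an isomorphism.*

*(b) The set $\mathcal F_{\mathcal D}$ contains a cusp form if and only if $\mathrm{Sel}_{\mathcal D}\ne0$.*

## 3. The equations of A

Let $t$ be the number of (us) and (st) primes, and let $\Sigma$ consist of these primes together with $p$. For $v\in\Sigma$, let $L_v$ be the universal graded ring for lifts of $G_v$ satisfying the chosen condition.

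### 3.1. Primes $\ell\ne p$

Write
$$\nu=\begin{pmatrix}x&y\\z&-x\end{pmatrix},\qquad\Phi-\ell u_\ell=\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}.$$
Since $\det\Phi$ is fixed, such pairs are parametrized by a free graded ring $Q_\ell$ with two variables in each of the degrees $1,0,-1$.

A (us) lift satisfies $\det\nu=0$, because $\det(1+\nu)=1$. Conversely, suppose $\det\nu=0$ and $\Phi\nu=\ell u_\ell\nu$. Taking adjugates gives $\nu\Phi=u_\ell\nu$. Hence $\Phi(1+\nu)\Phi^{-1}=1+\ell\nu=(1+\nu)^\ell$, and the pair defines a lift. So in case (us) we have $L_\ell=Q_\ell/\mathfrak j_\ell$, where
$$\mathfrak j_\ell=(x^2+yz,\ \alpha x+\beta z,\ \alpha y-\beta x,\ \gamma x+\delta z,\ \gamma y-\delta x).$$
In case (st) we add the generator $\alpha\delta-\beta\gamma$. (Such local rings are also studied in [BKM].)

**Lemma 3.1.** *There is a complex $F_3\to F_2\to F_1\to F_0=Q_\ell$ of finite free graded modules, with $H_0=L_\ell$, which is exact outside $\operatorname{Spec}L_\ell$. Its basis elements have degrees in $\{-1,0,1\}$. In case (us), the basis element of $F_3$ has degree $0$.*

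*Proof.* In case (us), the generators of $\mathfrak j_\ell$ are, up to sign, the $4\times4$ Pfaffians of
$$\begin{pmatrix}0&0&-z&x&\alpha\\0&0&x&y&\beta\\z&-x&0&0&\gamma\\-x&-y&0&0&\delta\\-\alpha&-\beta&-\gamma&-\delta&0\end{pmatrix}.$$
The $(i,j)$ entry has degree $s_i+s_j$, where $s=(0,1,-1,0,0)$. Take the Buchsbaum–Eisenbud complex [BE], with ranks $1,5,5,1$. The bases of $F_1,F_2,F_3$ have degrees $-s_i$, $s_i$ and $0$ respectively.

In case (st), the generators are, up to sign, the $2\times2$ minors of
$$\begin{pmatrix}\alpha&\gamma&-z&x\\\beta&\delta&x&y\end{pmatrix}.$$
The degree of an entry is the sum of a row degree from $(-\frac12,\frac12)$ and a column degree from $(\frac12,-\frac12,-\frac12,\frac12)$. Take the Eagon–Northcott complex [EN], with ranks $1,6,8,3$. For $i\geq1$, the degree of a basis element of $F_i$ is a sum of the degrees of $i+1$ distinct columns and of $i-1$ rows, with repetition of rows allowed. Such a sum lies in $\{-1,0,1\}$.

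Both complexes are base changes of the complexes for generic matrices, which are resolutions. So they are split exact wherever a generator of $\mathfrak j_\ell$ is invertible. ∎

### 3.2. The prime $p$

An ordinary lift over $D$ is the same as a triple: an element $\xi\in D_{-1}$, an unramified character $\lambda$ lifting $1$, and a cocycle of $G_p$ with values in $D_1(\psi\lambda^{-2})$.

In case (ord), put $\eta=\dim H^2(G_p,M_1)\in\{0,1\}$. By the local Euler characteristic formula, the tangent space has dimensions $2+\eta,\,1,\,1$ in degrees $1,0,-1$. Only the cocycle can be obstructed, and its obstruction lies in $H^2(G_p,M_1)$. Let $Q_p$ be the free graded ring with these numbers of variables. Then $L_p=Q_p$ if $\eta=0$. If $\eta=1$, then $L_p=Q_p/(h)$ for some $h\in\mathfrak m_{Q_p}^2$ of degree $1$.

In case (fl), the cocycle must come from units under Kummer theory over $\mathbf Q_p^{\rm ur}$. Such classes lift along every surjection of coefficient modules [Ki, §2.4], so there is no obstruction. The tangent space in degree $1$ is spanned by a coboundary and the Kummer class of $1+p$. So $L_p=Q_p$ is free with $2,1,1$ variables, and we put $\eta=0$.

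### 3.3. The global presentation

**Proposition 3.2.** *Assume (H1), (H2) or (H3). Then $A$ is a quotient of a free graded ring $Q$ with $n_+,n_0,n_-$ variables in degrees $1,0,-1$, which include the variables of each $Q_\ell$. The kernel is generated by the $t$ ideals $\mathfrak j_\ell$, together with*
$$n_+-t-1,\qquad n_0-t,\qquad n_--t$$
*further elements of degrees $1,0,-1$ respectively. Some of these may be zero.*

*Proof.* Let $L$ be the coproduct of the $L_v$ for $v\in\Sigma$, obtained by taking all their variables and equations together. Consider the restriction maps
$$\theta^1_j:H^1(G,M_j)\to\bigoplus_{v\in\Sigma}Z^1(G_v,M_j),\qquad\theta^2_j:H^2(G,M_j)\to\bigoplus_{v\in\Sigma}H^2(G_v,M_j),$$
where $\theta^1_j$ uses cocycles vanishing at $\iota$.

The degree $j$ part of the cotangent space of $A$ over $L$ is dual to $\ker\theta^1_j$. Let $g_j$ be its dimension. Adjoining to $L$ exactly $g_j$ free variables of degree $j$, for each $j$, gives a surjection $P\to A$ which is an isomorphism on cotangent spaces over $L$. Let $I$ be its kernel. Put $W_j=(I/\mathfrak m_PI)_j$ and $r_j=\dim W_j$. We claim that
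$$r_j\le\dim\ker\theta_j^2+\dim\operatorname{coker}\theta^1_j.\tag{3}$$

A nonzero functional $w$ on $W_j$ defines a quotient $P_w$ of $P$ which is a small extension of $A$ of degree $j$. As $P_w$ is an $L$-algebra, it carries local lifts at all $v\in\Sigma$. So the obstruction to extending $\rho$ to $P_w$ lies in $\ker\theta_j^2$. If it vanishes, compare an extension of $\rho$ with these local lifts. This gives a well-defined element of $\operatorname{coker}\theta^1_j$. Both constructions are linear in $w$.

If the second element also vanishes, some extension of $\rho$ restricts to the given local lifts. It then defines an $L$-algebra section $A\to P_w$. This section is surjective on cotangent spaces over $L$, hence surjective, which is impossible. This proves (3). In particular $g_j=r_j=0$ for $|j|\geq 2$.

For $j\in\{1,0,-1\}$, the Euler characteristic formulas give
$$\dim H^1(G,M_j)-\dim H^2(G,M_j)=1,$$
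$$\dim Z^1(G_v,M_j)-\dim H^2(G_v,M_j)=\begin{cases}1&v\ne p,\\2&v=p.\end{cases}$$
So (3) becomes
$$r_j\le g_j+t+1+\dim\operatorname{coker}\theta^2_j.\tag{4}$$
The total numbers of variables are
$$n_+=2t+2+\eta+g_1,\qquad n_0=2t+1+g_0,\qquad n_-=2t+1+g_{-1}.$$
If every $\theta^2_j$ is surjective, the proposition follows from (4), counting the $\eta$ local relations at $p$ among the elements of degree $1$.

Consider the Poitou–Tate sequence
$$H^2(G,M_j)\to\bigoplus_{v\in S}H^2(G_v,M_j)\to H^0(G,M_j^\vee(1))^\vee\to0.$$
The last term vanishes unless $M_j=\mathbf F(\omega)$, and each single summand of the middle term surjects onto it. So every $\theta^2_j$ is surjective under (H1) or (H2).

There remains the case (H3) with $\Sigma=S$. Here $\eta=1$, and only $\theta^2_1$ fails to be surjective, with a one-dimensional cokernel. We have one relation too many in degree $1$, and we show that $h$ is redundant.

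Let $D$ be the quotient of $Q$ by $\mathfrak m_Qh$ and all the other relations. Suppose $h\ne0$ in $D$. Then $D\to A$ is a small extension of degree $1$. The obstruction class in $H^2(G,\mathbf F(\omega))$ vanishes at all $\ell\ne p$ in $S$. Its local invariants sum to zero, so it also vanishes at $p$. Thus $\rho|_{G_p}$ extends to $D$. The extension is ordinary, because the equations of (ord) have degrees $0$ and $-1$, where $D$ and $A$ agree.

We obtain a second map $Q_p\to D$ which kills $h$ and agrees with the given one modulo $\mathbf Fh$. Two such maps agree on $\mathfrak m_{Q_p}^2$, which contains $h$. So $h=0$ in $D$ after all. By Nakayama's lemma $h$ is redundant. ∎

**Corollary 3.3.** *Under the same hypothesis, put $n=n_++n_0+n_-$. There is a complex*
$$F:\quad0\to F_{n-1}\to\dots\to F_0=Q$$
*of finite free graded $Q$-modules, with $H_0(F)=A$, which is exact outside $\operatorname{Spec}A$ and satisfies:*

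*(D1) every basis element has degree $<n_+$.*

*If there is no (st) prime, it also satisfies:*

*(D2) every basis element of $F_i$ with $i>n_0+n_-$ has degree $>-n_-$.*

*Proof.* Tensor the $t$ complexes of Lemma 3.1, over $Q$, with the Koszul complex on the further elements of Proposition 3.2. The length is $3t+(n-3t-1)=n-1$. Near any prime outside $\operatorname{Spec}A$, one factor is split exact.

The degree of a basis element is at most $t+(n_+-t-1)$, which gives (D1). It is at least $-t-(n_--t)=-n_-$.

Suppose a basis element has degree exactly $-n_-$. It then involves all the Koszul generators of degree $-1$, none of degree $1$, and at most $n_0-t$ of degree $0$. It also involves a basis element of degree $-1$ from each local complex. For a (us) prime, that element lies in $F_1$ or $F_2$. So if there is no (st) prime, the total index is at most $(n_--t)+(n_0-t)+2t=n_0+n_-$. ∎

## 4. Local cohomology along the reducible loci

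Write $Q=\mathcal O\{X,Y,Z\}$, where $X,Y,Z$ are the lists of variables of degrees $0,1,-1$. Let $F$ be as in Corollary 3.3.

**Proposition 4.1.**

*(a) If (D1) and (D2) hold and $A_0$ is finite over $\mathcal O$, then $A_0$ is torsion-free.*

*(b) If (D1) holds and $A_{-1}$ has finite length over $A_0$, then the variables $Z$ are nilpotent in $A$.*

*Proof.* We use two standard facts, over $Q$ or over $\bar Q=Q/\varpi$. Place $F_i$ in cohomological degree $-i$. First, if an ideal $\mathfrak a$ is generated by a homogeneous regular sequence of length $s$, then
$$H^i_{\mathfrak a}(F)=H_{s-i}\big(F\otimes H^s_{\mathfrak a}(Q)\big).\tag{5}$$
Second, if the homology of $F$ is killed by a power of a product $\mathfrak y\mathfrak z$ of homogeneous ideals, there is a graded Mayer–Vietoris exact sequence
$$H^i_{\mathfrak y}(F)\oplus H^i_{\mathfrak z}(F)\to H^i(F)\to H^{i+1}_{\mathfrak y+\mathfrak z}(F).\tag{6}$$

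(a) Work with $\bar F=F/\varpi$ over $\bar Q$. Put $\mathfrak y=(X,Y)$ and $\mathfrak z=(X,Z)$. Since $A_0/\varpi$ is Artinian, the elements $X_i$ and $Y_iZ_j$ are nilpotent in $A/\varpi$. The homology of $\bar F$ is supported on $\operatorname{Spec}A/\varpi$, so a power of $\mathfrak y\mathfrak z$ kills it. Apply (6) with $i=-1$, and examine the three local cohomology terms.

* The ideal $\mathfrak y+\mathfrak z$ is generated by a regular sequence of length $n$. Since $F_n=0$, (5) gives $H^0_{\mathfrak y+\mathfrak z}(\bar F)=0$.
* The module $H^{n_0+n_+}_{\mathfrak y}(\bar Q)$ is spanned by the monomials with negative exponents in all of $X,Y$ and nonnegative exponents in $Z$. These have degree at most $-n_+$. By (5) and (D1), $H^{-1}_{\mathfrak y}(\bar F)$ lies in negative degrees.
* Likewise $H^{n_0+n_-}_{\mathfrak z}(\bar Q)$ lies in degrees at least $n_-$. By (5), $H^{-1}_{\mathfrak z}(\bar F)$ is a subquotient of its tensor product with $F_{n_0+n_-+1}$. By (D2), it lies in positive degrees.

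So $H_1(\bar F)$ vanishes in degree $0$. The exact sequence $H_1(\bar F)\to A\xrightarrow{\varpi}A$ now shows that $A_0$ is torsion-free.

(b) Work over $Q$, with $\mathfrak y=(\varpi,X,Y)$ and $\mathfrak z=(Z)$. A power of $\mathfrak m_{A_0}$ kills each $Z_j$ in $A$. Hence $\varpi Z_j$, $X_iZ_j$ and $Y_iZ_j$ are nilpotent in $A$, and (6) applies. Take $i=0$.

The ideal $\mathfrak y+\mathfrak z$ is generated by a regular sequence of length $n+1$. Since $F_n=0$, we get $H^1_{\mathfrak y+\mathfrak z}(F)=0$. As in (a), condition (D1) shows that $H^0_{\mathfrak y}(F)$ lies in negative degrees. So $1\in A_0$ is in the image of $H^0_{\mathfrak z}(F)$. It is therefore killed by a power of $\mathfrak z$. ∎

## 5. Proofs of Theorems 2.1, A and C

**Lemma 5.1.** *Let $\mathcal D$ be any datum.*

*(a) The ring $R$ is finite over $\mathcal O$.*

*Let $\mathfrak p$ be a maximal ideal of $R[1/p]$, with residue field $K$ and local ring $R_{\mathfrak p}$.*

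*(b) If $\mathfrak r\not\subset\mathfrak p$, then $\mathfrak p$ comes from a cusp form in $\mathcal F_{\mathcal D}$, and $R_{\mathfrak p}=K$.*

*(c) If $\mathfrak r\subset\mathfrak p$, then $A_{-1}\otimes_RR_{\mathfrak p}=0$ and $R_{\mathfrak p}=K$. If moreover there is no (st) prime, $\mathfrak p$ comes from an Eisenstein series in $\mathcal F_{\mathcal D}$.*

*Proof.* (a) The ring $R$ is topologically generated by traces, so it is a quotient of the ring in (P). The Iwasawa algebra acts on $R$ through $\mathcal O$, because $\lambda$ is unramified.

(b) Some $b_0\in A_1$ is invertible in $A\otimes_RR_{\mathfrak p}$. Conjugating $\rho$ by $\mathrm{diag}(b_0^{-1},1)$ gives a representation over $R_{\mathfrak p}$. Its reduction over $K$ is absolutely irreducible, since the only $\iota$-stable lines are the two axes and neither is $G$-stable. By (SW), this reduction is $\rho_f$ for a newform $f$.

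In case (fl), $\rho_f$ is crystalline, since a lattice in it is a limit of finite flat representations. At a (us) or (st) prime with $\nu\neq0$, local–global compatibility shows that $f$ is Steinberg with $a_\ell(f)=u_\ell$. At an (st) prime we cannot have $\nu=0$, since the Frobenius eigenvalues $u_\ell$ and $\ell u_\ell$ would contradict the Ramanujan bound. So $f\in\mathcal F_{\mathcal D}$.

Suppose $R_{\mathfrak p}\ne K$. Then $R_{\mathfrak p}$ surjects onto $K[\varepsilon]/\varepsilon^2$. As traces generate $R$, we get a nonzero class in $H^1(G,\mathrm{ad}^0\rho_f)$. On $G_p$, the deformation is an extension of an unramified representation by the twist by $\psi$ of an unramified representation. Since $k\ge2$, it is de Rham, so the class lies in $H^1_g$ at $p$.

The Weil–Deligne representations of $\rho_f$ are generic. Hence for $\mathrm{ad}^0\rho_f$ we have $H^1_g=H^1_f$ at $p$, and $H^1=H^1_f$ at every $\ell\ne p$. So $H^1_f(\mathbf Q,\mathrm{ad}^0\rho_f)\neq0$.

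The two constituents of $\rho_f|_{G_p}$ have different Hodge–Tate weights. So any quadratic character $\chi$ with $\rho_f\cong\rho_f\otimes\chi$ is trivial on $G_p$. Thus $f$ has no CM by a subfield of $\mathbf Q(\mu_{p^\infty})$, and we have contradicted (NT).

(c) Modulo $\mathfrak r$, the functions $a$ and $d$ are characters, with $ad=\psi$ and $d|_{G_p}=\lambda$. So $d$ has pro-$p$ image and is unramified at $p$. By class field theory it factors through a finite abelian group $\Delta$. Hence $R/\mathfrak r$ is a quotient of $\mathcal O[\Delta]$, and $(R/\mathfrak r)[1/p]$ is reduced.

Suppose there is a nonzero $R$-linear map $A_{-1}\to K$. Applying it to $c$ gives a representation $\begin{pmatrix}a&0\\c&d\end{pmatrix}$ over $K$. It is non-split, since $c\neq0$ and $c(\iota)=0$. It splits on $G_p$ by (ord). So it defines a nonzero class in $H^1(G,V)$ which is trivial at $p$, where $V=K(\chi\kappa^{1-k})$ with $\chi$ of finite order.

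For $\ell\neq p$, neither $V$ nor $V^*(1)$ has $G_\ell$-invariants, so $H^1(G_\ell,V)=0$. The class is therefore locally trivial everywhere. By Poitou–Tate duality, $H^2(G,V^*(1))\ne0$. This contradicts (So).

By Nakayama's lemma, $A_{-1}\otimes R_{\mathfrak p}=0$. Hence $\mathfrak rR_{\mathfrak p}=0$, so $R_{\mathfrak p}$ is reduced and equals $K$. Finally, $a\oplus d$ is the representation of an Eisenstein series of weight $k$. It is unramified at the (us) primes because $\nu^2=0$, and it is crystalline in case (fl). ∎

**Proof of Theorem 2.1.** (a) By Lemma 5.1(a), Corollary 3.3 and Proposition 4.1(a), the ring $R$ is torsion-free. By Lemma 5.1(b) and (c), $R[1/p]$ is a product of fields, each of which comes from $\mathcal F_{\mathcal D}$. So the surjection $R\to\mathbb T_{\mathcal D}$ is injective.

(b) A cusp form gives a point of $R$ at which $\mathfrak r\ne0$. Then $A_{-1}\ne0$, so $\mathrm{Sel}_{\mathcal D}\neq0$.

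Conversely, a nonzero Selmer class gives a surjection $A\to\mathbf F[T]$ by (2). So the variables $Z$ are not all nilpotent in $A$. By Proposition 4.1(b), $A_{-1}$ has infinite length. It is finite over $\mathcal O$, so $A_{-1}\otimes R_{\mathfrak p}\neq0$ for some maximal ideal $\mathfrak p$ of $R[1/p]$. By Lemma 5.1, $\mathfrak p$ comes from a cusp form in $\mathcal F_{\mathcal D}$. ∎

**Proof of Theorem A.** Take (ord) at $p$ and let all other primes be free. Theorem 2.1(a) applies unless $S=\{p\}$ and $\bar\psi=\omega^{-1}$.

In that case $H^1(G,M_{-1})$ is spanned by the Kummer class of $p$, which is nontrivial at $p$. So $\mathrm{Sel}_{\mathcal D}=0$ and $\mathfrak r=0$. The character $d$ is then unramified everywhere, hence trivial. Therefore $R=\mathcal O=\mathbb T$. ∎

**Proof of Theorem C.** Take $\psi=\kappa^{k-1}$ and $u_\ell=-\epsilon_\ell\ell^{k/2-1}$. A newform of level $N$ with sign $\epsilon_\ell$ has $a_\ell=u_\ell$, and $\phi_\ell$ has eigenvalues $u_\ell$ and $\ell u_\ell$. If the newform lifts $\bar\rho$, one of these is congruent to $1$. So condition 1 is necessary, and we assume it from now on.

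Let $S$ be the set of primes dividing $Np$. Let $\mathcal D$ be (ord) at $p$ and (st) at each $\ell\mid N$. Since $4\le k\le p-3$, hypothesis (H1) holds.

The cusp forms in $\mathcal F_{\mathcal D}$ are exactly the newforms in the theorem. In one direction, an ordinary representation with determinant $\kappa^{k-1}$ and $k>2$ is crystalline, so the level is exactly $N$. In the other, a newform of weight $k<p$ and level prime to $p$ with reducible reduction is ordinary, by Fontaine–Laffaille theory. Its unramified quotient lifts $1$ because $\omega^{k-1}$ is ramified.

By Theorem 2.1(b), it remains to show that $\mathrm{Sel}_{\mathcal D}\neq0$ is equivalent to condition 2.

Suppose first that $\ell u_\ell\not\equiv1$ for all $\ell\mid N$. Then $\mathrm{Sel}_{\mathcal D}$ is the group of everywhere unramified classes with coefficients in $\mathbf F(\omega^{1-k})$. By the Herbrand–Ribet theorem it is nonzero exactly when $p\mid B_k$.

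Suppose instead that $\ell u_\ell\equiv1$ for some $\ell\mid N$, so that condition 2 holds. Then $\ell^k\equiv1$, and so $H^2(G_\ell,M_{-1})\neq0$. Let $G'$ be the quotient of $G$ unramified outside $\{p,\ell,\infty\}$. By Poitou–Tate, $H^2(G',M_{-1})\ne0$. The Euler characteristic formula gives $\dim H^1(G',M_{-1})\ge2$. Since $\dim H^1(G_p,M_{-1})=1$, some nonzero class is trivial at $p$. This class lies in $\mathrm{Sel}_{\mathcal D}$. ∎

## 6. Proof of Theorem B

Take $\mathcal O=\mathbf Z_p$ and $\psi=\kappa$, and let $S$ be the set of primes dividing $Np$. At each $\ell\mid N$ with $\ell\ne p$, impose (us) with $u_\ell=-\epsilon_\ell$. At $p$, impose (ord) if $p\mid N$ and $\epsilon_p=-1$, and (fl) otherwise. For this datum $\mathcal D$ we have $R_{\mathcal D}=R_N^\epsilon$.

We also have $\mathbb T_{\mathcal D}=\mathbb T_N^\epsilon$. Both rings are reduced and torsion-free, and they have the same eigensystems. These are the Eisenstein system $1+\kappa$ and the congruent newforms of level $N'\mid N$ with signs $\epsilon_\ell$ at the primes $\ell\mid N'$. The $w_\ell$ act as scalars. When $p\nmid N$, the operator $T_p$ is the image of $\lambda(\phi_p)+p\lambda(\phi_p)^{-1}\in R_{\mathcal D}$.

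In case (ord), hypothesis (H3) holds and Theorem 2.1(a) finishes the proof. In case (fl) we may assume $p\nmid N$, since removing $p$ from $N$ does not change the datum. None of (H1)–(H3) holds, so we add an auxiliary prime and then remove it.

**Step 1: adding a prime.** Choose a prime $q\nmid Np$ with $q\not\equiv\pm1\pmod p$. Let $\mathcal D'$ be $\mathcal D$ with $q$ added as a free prime, and enlarge $G$ accordingly.

For $f\in\mathcal F_{\mathcal D'}$, the eigenvalues $\zeta^{\pm1}$ of $\rho_f(\tau_q)$ are congruent to $1$ and satisfy $\zeta^q=\zeta^{\pm1}$. So $\zeta=1$. If $\rho_f$ is ramified at $q$, then $f$ is Steinberg with $a_q(f)=\pm1$. The congruence $a_q(f)(1+q)\equiv1+q$ then forces $a_q(f)=1$. Hence Theorem 2.1(a) gives
$$R':=R_{\mathcal D'}=\mathbb T^{\epsilon'}_{Nq},$$
where $\epsilon'$ extends $\epsilon$ by $\epsilon'_q=-1$.

Put $\nu=\rho(\tau_q)-1$. Let $\mathfrak a\subset R'$ be the ideal generated by the elements $\operatorname{tr}(\nu\rho(g))$ for $g\in G$. We have surjections
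$$R'/\mathfrak a\to R_N^\epsilon\to\mathbb T_N^\epsilon.\tag{7}$$
It suffices to show that their composite is injective.

**Step 2: three facts about the Jacobian.** Let $\mathbb T^0$ be the cuspidal quotient of $R'$. If $\mathbb T^0=0$, then $R'=\mathbf Z_p$ and we are done. Otherwise let $\mathfrak m$ be its maximal ideal, and put $J=J_0(Nq)$ and $H=(T_pJ)_{\mathfrak m}$.

The module $H[1/p]$ is free of rank two over $\mathbb T^0[1/p]$. The Galois module $H/\mathfrak mH$ is Cartier dual to $J[\mathfrak m]$, and its constituents are $\mu_p$ and $\mathbf Z/p$. Fix $\ell_0\mid N$ with $\epsilon_{\ell_0}=-1$.

(i) *The constituent $\mu_p$ occurs at most once in $H/\mathfrak mH$.* The group $J(\overline{\mathbf F}_p)[\mathfrak m]$ has dimension at most one. This is Mazur's $q$-expansion argument, carried out for the Hecke algebra containing the $w_\ell$ by Ohta [O, §3.5]. By the connected–étale sequence, $\mathbf Z/p$ occurs at most once in $J[\mathfrak m]$. Now dualize.

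(ii) *The module $H/\mathfrak mH$ has no quotient $\mathbf Z/p$.* Otherwise $\mu_p\subset J[\mathfrak m]$. Vatsal [V, Thm. 1.1] proved that, for an odd prime $p$ of semistable reduction, every $\mu_p\subset J$ lies in the Shimura subgroup. That subgroup consists of characters of $(\mathbf Z/Nq)^\times$. On it, $w_\ell$ inverts the component at $\ell$ and fixes the other components [LO]. A character of odd order that is inverted by both $w_{\ell_0}$ and $w_q$ is therefore trivial. This is a contradiction.

(iii) *The module $H/\nu H$ is torsion-free.* By Grothendieck's monodromy pairing, its torsion is the $\mathfrak m$-part of the component group of $J$ at $q$. Let $Y$ be the free $\mathbf Z_p$-module on the supersingular points in characteristic $q$, and $Y^0$ its degree zero part. The $p$-part of the component group is $\operatorname{Hom}(Y^0,\mathbf Z_p)/Y^0$. The pairing on $Y$ is perfect since $p\ge5$, so this group is a quotient of $Y/Y^0$. The involution $w_{\ell_0}$ preserves each of the two components of the special fibre and permutes the supersingular points. So it acts as $+1$ on $Y/Y^0$. Since $w_{\ell_0}+1\in\mathfrak m$, the $\mathfrak m$-part vanishes.

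**Step 3: removing the prime.** Let $E$ be the image of $\mathbb T^0[G]$ in $\operatorname{End}(H)$. Modulo $\mathfrak m$, the characteristic polynomial of $\phi_q$ has the distinct roots $q$ and $1$. Let $e\in E$ be the idempotent belonging to the root that lifts $q$. It acts as $1$ on the constituents $\mu_p$ and as $0$ on the constituents $\mathbf Z/p$.

In each $\rho_f$, the idempotent $e$ has rank one and $\phi_q\nu=q\nu$. Therefore
$$e\nu=\nu,\qquad exe=\operatorname{tr}(ex)\,e\quad\text{for all }x\in E.\tag{8}$$

By (i), $eH=\mathbb T^0v$ for some vector $v$. This module is faithful, hence free. The quotient $H/Ev$ is killed by $e$. If it were nonzero it would have a quotient $\mathbf Z/p$, contrary to (ii). So $H=Ev$, and (8) gives
$$\nu H=e\nu Ee\,v=\operatorname{tr}(\nu E)\,v=\mathfrak a v.$$
Thus $\mathbb T^0/\mathfrak a\mathbb T^0\cong eH/\nu H$, which is torsion-free by (iii).

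Now let $x\in R'$ map to zero in $\mathbb T_N^\epsilon$. In the product of fields $R'[1/p]$, the element $x$ is supported on the cusp forms ramified at $q$. The ideal $\mathfrak a$ is nonzero at each such form, because $\nu\neq0$ and $\rho_f$ is absolutely irreducible. So $p^mx\in\mathfrak a$ for some $m$.

By torsion-freeness, there is $y\in\mathfrak a$ with the same image as $x$ in $\mathbb T^0$. Both $x$ and $y$ vanish at the unique Eisenstein point of $R'$, since it factors through $\mathbb T_N^\epsilon$. As $R'$ is reduced and torsion-free, $x=y\in\mathfrak a$. So the composite (7) is injective. ∎
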